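\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}

\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator*{\mean}{mean}
\def\Four{\mathcal{F}\mathrm{our}}
\def\GL{\mathsf{GL}}
\def\bF{{\mathbb F}}\def\bG{{\mathbb G}}\def\bA{{\mathbb A}}\def\bZ{{\mathbb Z}}
\def\bR{{\mathbf R}}\def\Qbar{\overline{\mathbb Q}_\ell}
\def\cL{\mathcal{L}}\def\cO{\mathcal{O}}\def\cU{\mathcal{U}}
\def\sfA{\mathsf{A}}\def\sfE{\mathsf{E}}\def\sfF{\mathsf{F}}\def\sfG{\mathsf{G}}
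\def\sfK{\mathsf{K}}\def\sfN{\mathsf{N}}\def\sfP{\mathsf{P}}\def\sfR{\mathsf{R}}
\def\inj{\mathrm{inj}}\def\good{\mathrm{good}}\def\tors{\mathrm{tors}}\def\rss{\mathrm{rss}}
\newcommand{\un}[1]{\underline{#1}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\done}[1]{\hfill$\square_{\textrm{\tiny #1}}$\medskip}

\begin{document}

\title[Hecke eigensheaves in all ranks]{Hecke eigensheaves for local systems with indecomposable unipotent ramification: a short proof in all ranks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sfE$ be an irreducible local system of rank $n$ on a curve over a finite field, with indecomposable unipotent ramification. For $n\leq 3$ Heinloth proved that a parabolic version of Laumon's construction attaches a Hecke eigensheaf to $\sfE$. We give a short proof of this theorem which works for every $n$. It needs neither a vanishing theorem for averaging functors nor a formula for a Whittaker function. Both are replaced by the fact that constant terms commute with the Fourier transforms in the construction.
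\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Let $C$ be a smooth projective curve over $\bF_q$, let $S\subset C(\bF_q)$, and let $\sfE$ be an irreducible $\ell$-adic local system of rank $n$ on $C-S$. Lafforgue \cite{Laf} attaches to $\sfE$ a cusp form on $\GL_n$. The geometric Langlands correspondence asks for a perverse sheaf which has this form as its trace function and which satisfies the Hecke relations as a sheaf.

For $S=\emptyset$ such a sheaf was found by Drinfeld \cite{Dr1} in rank $2$. Laumon \cite{La1,La3} proposed a candidate in any rank, obtained from a sheaf on the stack of torsion sheaves by a sequence of Fourier transforms. Before each transform one has to extend a perverse sheaf from an open substack. The central difficulty is to show that these extensions are \emph{clean}, that is, $j_!=j_{!*}$. Frenkel, Gaitsgory and Vilonen \cite{FGV} derived this from a vanishing theorem for averaging functors (see also \cite{Ga}).

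Now suppose that the monodromy at each point of $S$ is a single unipotent Jordan block. The cusp form then lives on the stack $\Bun_{n,S}$ of bundles with full flags at $S$. Drinfeld \cite{Dr2} treated rank $2$. Heinloth \cite{He} carried Laumon's construction and the method of \cite{FGV} over to parabolic sheaves. He obtained the eigensheaf for $n\leq3$ and reduced higher ranks to a parabolic vanishing conjecture. More recent constructions of tamely ramified eigensheaves follow other routes: see \cite{Fa} for $D$-modules in characteristic $0$, and \cite{O1,O2} for $\ell$-adic sheaves. The latter papers start from the geometric Langlands equivalence in characteristic $0$. They assume a simply connected group, dense monodromy, genus at least $2$, and conditions on the characteristic.

We prove Heinloth's theorem \cite[Theorem 2.5]{He} without the bound on the rank. In short form:

\medskip
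\noindent{\bf Theorem \ref{main}.} {\em Let $\sfE$ be an irreducible local system of any rank $n$ on $C-S$ with indecomposable unipotent ramification at $S$. Then the extensions in Laumon's construction are clean, and the result descends to a perverse Hecke eigensheaf $\sfA_\sfE$ on $\Bun_{n,S}$, irreducible on each component.}
\medskip

The idea is to run the construction backwards on the level of functions. We extend the cusp form from bundles to coherent sheaves by an explicit formula, and apply the inverse Fourier transforms to it. Averaging over extensions with a fixed subsheaf, or with a fixed quotient, commutes with these transforms (Lemma \ref{commute}). If the fixed sheaf is a torsion sheaf, this shows that we arrive at the trace function of the sheaf from which Laumon starts. If it is a bundle, cuspidality gives the vanishing of certain sums, and weights turn this vanishing into cleanness.

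This removes from the proof in \cite{He} the calculation of the Steinberg Whittaker function (\S1 there), Drinfeld's compactification (\S5), and the vanishing theorem with its induction over groups of smaller rank (\S7). Like \cite{He} we rely on Lafforgue's theorem and on the theory of weights, but we apply the former only to $\sfE$ itself. We also use Green's formula for Hall algebras and Braden's purity theorem. No result of \cite{He} is used.

The definitions in Section 1 are Heinloth's, and so is the idea in Section 2 of excluding unwanted summands by looking at their constant terms. From \cite{FGV} we take the auxiliary vector bundle and the induction on torsion in Section 5, as well as the descent by traces and the extension by twisting in Section 6. The treatment of cusp forms by the Hall coproduct goes back to Kapranov \cite{Ka}. The Fourier expansion is that of Piatetski-Shapiro and Shalika \cite{Sha}. Lemma \ref{unique} is a statement about a parabolic version of the mirabolic Hall bimodule of \cite{FGT}. The principle that cuspidality forces cleanness is familiar from Lusztig's character sheaves \cite{Lu}.

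The article is organized as follows. Section 1 recalls the construction and states the theorem in full. Section 2 determines the trace function of the Whittaker sheaf. Sections 3 and 4 deal only with functions: we extend the cusp form and compute its Fourier coefficients. Cleanness is proved in Section 5, descent and the Hecke property in Section 6.

\setcounter{section}{-1}
\section{Notations and preliminary remarks}

\subsection{The curve and the local system}\label{setup}
The curve $C$ is geometrically connected, and $j_C:C-S\to C$ is the inclusion. At each $p\in S$ inertia acts unipotently on $\sfE$, and the stalk $(j_{C,*}\sfE)_p$ is a line, with Frobenius eigenvalue $\lambda_p$. As in \cite{FGV}, irreducible means geometrically irreducible. For $S\neq\emptyset$ this follows from irreducibility over $\bF_q$, because $\sfE$ is then geometrically semisimple and indecomposable. For a closed point $x\in C$ put $q_x:=q^{\deg x}$ and
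$$h_x(t):=\det\big(1-t\Frob_x,(j_{C,*}\sfE)_x\big)^{-1}.$$
Twisting $\sfE$ by a rank one sheaf on $\mathrm{Spec}\,\bF_q$ twists the sheaves of degree $d$ below by its $d$-th power. We may therefore assume that $\det\sfE$ has finite order \cite[1.3.4]{De}. Then $\sfE$ is pure of weight $0$ \cite[VII.6]{Laf}.

\subsection{Weights and trace functions}
We write $\tr_\sfK$ for the trace function of a complex $\sfK$. Statements about functions are written over $\bF_q$ and are applied over every finite extension. All quasi-compact open parts of our stacks are quotients of schemes by connected groups, so the following facts apply to them.

\smallskip\noindent(W1) Smooth pull-back, proper push-forward and middle extension preserve purity and weight \cite{De}, \cite[\S5]{BBD}. The Fourier transform $\Four$ for a vector bundle of rank $r$, taken with respect to a fixed nontrivial character $\psi$ of $\bF_q$ and with the shift $[r]$, preserves irreducible perverse sheaves and raises weights by $r$ \cite[\S1.3]{La2}.

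\smallskip\noindent(W2) The trace functions determine the class of $\sfK$ in the Grothendieck group \cite[1.1.2]{La2}. If $\sfK$ is pure of weight $w$, then ${}^pH^i\sfK$ is pure of weight $w+i$ \cite[5.4.4]{BBD}, so nothing cancels in this class. Hence $w$ and $\tr_\sfK$ determine the \emph{constituents} of $\sfK$, by which we mean the simple subquotients of the ${}^pH^i\sfK$, each placed in its degree. In particular a pure complex with trace function $0$ is zero. If it has the weight and the trace function of a shifted irreducible perverse sheaf, it is isomorphic to that sheaf.

\smallskip\noindent(W3) Let $\bG_m$ act on a normal variety $X$, with attracting set $g:X^+\to X$ and limit map $\pi:X^+\to X^{\bG_m}$. If $\sfK$ is equivariant and pure of weight $w$, then $\bR\pi_!g^*\sfK$ is pure of weight $w$. If $\pi$ is a vector bundle with the scaling action and zero section $z$, then $\bR\pi_!\sfK\cong z^!\sfK$, and both $z^!\sfK$ and $z^*\sfK$ are pure of weight $w$ \cite[Lemma 6, Theorem 8]{Br}.

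\subsection{Parabolic sheaves}
A \emph{parabolic sheaf} $M$ consists of coherent sheaves $M^{(i,p)}$ for $i\in\bZ$, $p\in S$, and maps $M^{(i,p)}\to M^{(i+1,p)}$. One requires that $M^{(0,p)}=M^{(0)}$ is independent of $p$, that $M^{(i+n,p)}=M^{(i,p)}(p)$, and that $n$ consecutive maps compose to the natural one. These objects are the coherent sheaves on the $n$-th root stack of $(C,S)$ \cite{BV}, or equivalently the modules over a hereditary order on $C$. All groups $\Hom$ and $\Ext$ are taken in this abelian category. Torsion free objects are called \emph{bundles}.

The \emph{class} of $M$ consists of its rank and the degrees of all $M^{(i,p)}$. For a torsion sheaf $T$ put $\deg T:=\deg T^{(0)}$. We say that $T$ has \emph{constant degree} if all $T^{(i,p)}$ have this degree. For $k\in\bZ$ let $\Omega^k$ be the parabolic line bundle with $0$-th term $\Omega_C^{\otimes k}(\lfloor k(n-1)/n\rfloor S)$ which jumps from index $i-1$ to $i$ exactly for $i\equiv k \bmod n$. We use the following standard facts; see \cite{Yo} for the homological algebra and \cite[Lecture 3]{Sch} for the cyclic quiver.

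\smallskip\noindent(P1) $\Ext^2=0$, and $\chi:=\dim\Hom-\dim\Ext^1$ depends only on classes. For a bundle $V$ and a torsion sheaf $T$ we have $\Ext^1(V,T)=0=\Hom(T,V)$. If $T$ has constant degree, then $\chi(M,T)=-\chi(T,M)=\rank M\cdot\deg T$.

\smallskip\noindent(P2) Serre duality gives a perfect pairing $\langle\,,\rangle$ between $\Ext^1(M,\Omega^k)$ and $\Hom(\Omega^{k-1},M)$, functorial in $M$. Likewise $\Hom(M,\Omega^k)$ is dual to $\Ext^1(\Omega^{k-1},M)$.

\smallskip\noindent(P3) Torsion sheaves at $p\in S$ are nilpotent representations of the cyclic quiver with $n$ vertices. Every indecomposable torsion sheaf is uniserial, and is determined by its length together with its top or its socle. Those of constant degree are the $P_{ax}$, where $P$ is a parabolic line bundle, $x$ is a closed point and $P_D:=P/P(-D)$.

\smallskip\noindent(P4) The stacks of parabolic sheaves are smooth. The stack of exact sequences $0\to B\to M\to A\to0$ with fixed classes is proper over the stack of the $M$, and smooth over it where $\Ext^1(B,A)=0$. It is smooth over the stack of pairs $(A,B)$, and is the vector bundle $\Ext^1(A,B)$ where $\Hom(A,B)=0$.

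\subsection{Averages over extensions}
For a function $\varphi$ on isomorphism classes of parabolic sheaves put
$$\Delta\varphi(A,B):=\mean_{e\in\Ext^1(A,B)}\varphi(A_e),$$
where $0\to B\to A_e\to A\to 0$ represents $e$. This is the mean of $\varphi$ over the groupoid of extensions, whose mass $q^{-\chi(A,B)}$ depends only on classes. Therefore a mean over all three-step filtrations with given subquotients can be computed by forming the two extensions in either order. We call this \emph{coassociativity}.

If $\varphi'$ is supported on torsion sheaves, put $(\varphi*\varphi')(M):=\sum_{T\subset M}\varphi(M/T)\varphi'(T)$. Green's formula (\cite{Gr}, \cite[\S1.5]{Sch}) holds in any hereditary category with finite $\Hom$ and $\Ext^1$. In our notation it reads
\begin{equation}\label{green}
\Delta(\varphi*\varphi')(A,B)=\sum_{A'\subset A,\;B'\subset B}q^{\chi(A',B/B')}\,\Delta\varphi(A/A',B/B')\,\Delta\varphi'(A',B').
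\end{equation}
A function $\varphi$ on torsion sheaves is \emph{multiplicative} if $\varphi(0)=1$ and $\Delta\varphi(A,B)=\varphi(A)\varphi(B)$.

\begin{lemma}\label{indec}
Let $\varphi$ be a function on the torsion sheaves of a fixed nonzero class. Suppose that $\varphi$ vanishes on indecomposable sheaves and that $\Delta\varphi(A,B)=0$ whenever $A,B\neq0$. Then $\varphi=0$. Hence a multiplicative function is determined by its values on indecomposable sheaves.
\end{lemma}
\pf If $0\neq e\in\Ext^1(A,B)$, the identity of $A$ does not lift to $A_e$, so $\dim\End(A_e)<\dim\End(A\oplus B)$. By induction on $\dim\End$, the equation $\Delta\varphi(A,B)=0$ therefore gives $\varphi(A\oplus B)=0$. The last assertion follows by induction on the class. \done{Lemma}

\section{Laumon's construction for parabolic sheaves}

This section recalls the definitions of \cite[\S2]{He}.

\subsection{The Whittaker sheaf}
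Let $\Coh_0^d$ be the stack of torsion sheaves of constant degree $d$. It has dimension $0$. Let $\Coh_0^{d,\rss}$ be the open substack of the sheaves $\cO_D$ with $D$ reduced and disjoint from $S$. The symmetric power $\sfE^{(d)}$ defines an irreducible local system on it. The \emph{Whittaker sheaf} $\cL^d_\sfE$ is its middle extension to $\Coh_0^d$. It is pure of weight $0$.

We denote by $L$ the function on torsion sheaves which equals $\tr_{\cL^d_\sfE}$ in constant degree $d$ and is $0$ on sheaves of non-constant degree.

\subsection{The Fourier transforms}
Let $\Coh_k^d$ be the stack of parabolic sheaves of rank $k$ whose degrees all exceed those of $\Omega^{k-1}\oplus\dots\oplus\Omega^0$ by $d$. The bundles in $\Coh_n^d$ carry full flags, and they form the connected components $\Bun^d_{n,S}$, $d\in\bZ$, of $\Bun_{n,S}$.

Call $M$ \emph{good} if $\Ext^1(\Omega^i,M)=0$ for $0\leq i<n$.\footnote{The index $i=0$ is not listed in \cite{He}. The construction there presupposes it, since it is the condition that makes $\Hom_1$ a vector bundle.} This is an open condition. It holds for torsion sheaves and passes to quotients and extensions.

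Fix $d\geq0$. For $1\leq k\leq n$ let $\Hom_k$ and $\Ext_k$ be the dual vector bundles over the good part of $\Coh_k^d$ with fibres $\Hom(\Omega^{k-1},M)$ and $\Ext^1(M,\Omega^k)$. Their rank $r_k=\chi(\Omega^{k-1},M)$ is $d$ plus a constant. Let $j:\Hom_k^\inj\to\Hom_k$ be the locus of injective maps. A map from $\Omega^{k-1}$ fails to be injective exactly if it lands in $M_\tors$. Passing to the cokernel defines open embeddings $\iota:\Hom_{k+1}^\inj\to\Ext_k$, and a map $\mathit{quot}:\Hom_1^\inj\to\Coh_0^d$ which makes $\Hom_1^\inj$ an open part of a vector bundle of rank $d$. Define complexes on $\Hom_k^\inj$ by
\begin{gather*}
\sfF^1_\sfE=\sfF^1_{\sfE,!}:=\mathit{quot}^*\cL^d_\sfE[d],\\
\sfF^{k+1}_\sfE:=\iota^*\Four(j_{!*}\sfF^k_\sfE),\qquad
\sfF^{k+1}_{\sfE,!}:=\iota^*\Four(j_!\sfF^k_{\sfE,!}).
\end{gather*}
By (W1), $\sfF^k_\sfE$ is zero or an irreducible perverse sheaf, pure of weight $w_k:=d+r_1+\dots+r_{k-1}$.

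\subsection{Hecke operators and the main theorem}
Let $\un\epsilon\neq\un0$ be a class of torsion sheaves with all degrees in $\{0,1\}$. Write $\overline{\Coh}{}_0^{\un\epsilon}$ for the stack of these sheaves with the scalar automorphisms divided out. The sheaf $\cL^1_\sfE$ descends to a sheaf $\overline\cL{}^1_\sfE$ on $\overline{\Coh}{}_0^{\un1}$.

Consider the stack of pairs $V\subset M$ with $M\in\Bun_{n,S}$ and $M/V$ of class $\un\epsilon$. For a complex $\sfK$ on $\Bun_{n,S}$, define $H^{\un\epsilon}\sfK$ by pulling back along $M$ and taking the direct image with compact supports along $(V,M/V)$, where $M/V$ is regarded as a point of $\overline{\Coh}{}_0^{\un\epsilon}$. For $\un\epsilon=\un1$ we may replace $M/V$ by its support. This defines $H^1_C\sfK$ on $\Bun_{n,S}\times C$. We abbreviate $\{m\}:=[-m](-m)$.

\begin{thm}\label{main}
Let $\sfE$ be an irreducible local system of rank $n\geq1$ on $C-S$ with indecomposable unipotent ramification at $S$.
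\begin{enumerate}
\item $\sfF^k_\sfE\cong\sfF^k_{\sfE,!}$ for all $d\geq 0$ and all $k\leq n$.
\item Over the good bundles, $\sfF^n_\sfE[-r_n]$ is, for every $d$, the pull-back of a perverse sheaf $\sfA_\sfE^\good$ on $\Bun_{n,S}^\good$. This sheaf is nonzero in every sufficiently large degree.
\item Up to isomorphism, $\sfA_\sfE^\good$ has a unique perverse extension $\sfA_\sfE$ to $\Bun_{n,S}$ such that
\begin{align*}
H^{\un1}\sfA_\sfE&\cong\sfA_\sfE\boxtimes\overline\cL{}^1_\sfE\{n-1\},\\
H^{\un\epsilon}\sfA_\sfE&=0\qquad\text{for }\un0<\un\epsilon<\un1,\\
H^1_C\sfA_\sfE&\cong\sfA_\sfE\boxtimes j_{C,*}\sfE\{n-1\},
\end{align*}
and $H^1_CH^1_C\sfA_\sfE\cong\sfA_\sfE\boxtimes j_{C,*}\sfE\boxtimes j_{C,*}\sfE\{2n-2\}$ is $S_2$-equivariant. It is irreducible on each $\Bun^d_{n,S}$.
\end{enumerate}
\end{thm}

\noindent{\bf Remark:} The shift and twist $\{n-1\}$ are suppressed in \cite[Theorem 2.5]{He} and are written out in \S6 there. As in \cite[\S1.1]{FGV}, the $S_2$-action is the one that exchanges modifications at distinct points of $C-S$. It extends uniquely over $C\times C$, since the sheaves involved are middle extensions.

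\section{The trace function of the Whittaker sheaf}

The aim of this section is to prove:

\begin{prop}\label{mult}
The function $L$ is multiplicative. For every parabolic line bundle $P$ and every closed point $x$ we have $\sum_{a\geq0}L(P_{ax})t^a=h_x(t)$.
\end{prop}

\subsection{Degree one}
\begin{lemma}\label{one}
Let $T\in\Coh_0^1(\bF_q)$ be supported at $p\in S$, and suppose that $r$ of the $n$ maps $T^{(i-1,p)}\to T^{(i,p)}$, $1\le i\le n$, vanish. Then $L(T)=\lambda_p(1-q)^{r-1}$. Consequently $\Delta L(A,B)=0$ if $A,B\neq0$ and $A\oplus B\in\Coh_0^1$.
\end{lemma}
\pf Let $t$ be an \'etale coordinate vanishing only at $p$, on a neighbourhood $C'$ with $C'\cap S=\{p\}$. Trivializing the $n$ lines $T^{(i,p)}$ gives the smooth chart
$$X=\{(x,y_1,\dots,y_n)\in C'\times\bA^n\mid t(x)=y_1\cdots y_n\}$$
of $\Coh_0^1$, in which the $y_i$ are the $n$ maps. Let $\Psi$ be the nearby cycles of $\Qbar$ for the semistable family $X\to C'$ at $p$. By \cite[\S\S3--4]{Il}, $\Psi[n-1]$ is perverse, inertia acts trivially on the cohomology sheaves of $\Psi$, and the stalk at a point where $r$ coordinates vanish is $H^*(\bG_m^{r-1})$. This stalk has trace $(1-q)^{r-1}$. Since $\Psi$ has only $n$ cohomology sheaves, the logarithm $\sfN$ of the monodromy satisfies $\sfN^n=0$ on $\Psi$.

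Let $W$ be the representation of the local Galois group given by $\sfE$. The restriction of a middle extension to the special fibre is, up to shift, the kernel of $\sfN$ on the nearby cycles (\cite[4.1.12]{BBD}, \cite{Be}). So $\cL^1_\sfE[n-1]$ restricts to the kernel of $\sfN\otimes1+1\otimes\sfN$ on the perverse sheaf $W\otimes\Psi[n-1]$.

Fix a lift of Frobenius and an eigenbasis $b_0,\dots,b_{n-1}$ of $W$ with $\sfN b_0=0$ and $\sfN b_i=b_{i-1}$. The kernel consists of the $\sum b_i\otimes a_i$ with $a_i=(-\sfN)^ia_0$ and $\sfN^na_0=0$. The last condition is empty. Thus the kernel projects isomorphically onto $b_0\otimes\Psi[n-1]$, which gives the formula.

For the second assertion, note that $A$ and $B$ are supported at one point $p\in S$ and occupy complementary sets of vertices of the cyclic quiver. In any extension the arrows from $B$ to $A$ vanish, while the arrows from $A$ to $B$ are coordinates on $\Ext^1(A,B)$. There is at least one arrow of each kind. Summing $L$ over one such coordinate gives a multiple of $(q-1)+(1-q)=0$. \done{Lemma}

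\subsection{Arbitrary degree}
Let $\alpha,\beta$ be classes of torsion sheaves and let $\sfK$ be a complex on the stack of sheaves of class $\alpha+\beta$. Pull $\sfK$ back to the stack of extensions, take the direct image with compact supports to the stack of pairs $(A,B)$, and apply $\{\chi(\alpha,\beta)\}$. The resulting complex $\Res\sfK$ has trace function $\Delta\tr_\sfK$.

\emph{The functor $\Res$ preserves purity of weight $0$.} Indeed, the torsion sheaves supported in an affine open part of $C$ are the finite-dimensional modules over a finitely generated algebra. So they form stacks $[X/\GL_m]$, where $X$ is the smooth affine scheme of module structures on an $m$-dimensional space. Decompose this space into two summands and let $\bG_m$ scale one of them. The fixed points are the block diagonal structures, and the attracting set consists of the block triangular ones. The stack of extensions is the quotient of this set by the block triangular group. In these charts $\Res$ is therefore the functor of (W3), up to a shift and twist $[2i](i)$.

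\medskip
\noindent{\bf Proof of Proposition \ref{mult}:} Consider the stack of flags $T_1\subset\dots\subset T_d$ with $T_i\in\Coh_0^i$. It is smooth over $(\Coh_0^1)^d$ and proper over $\Coh_0^d$. Pulling back and pushing forward $(\cL^1_\sfE)^{\boxtimes d}$ gives a pure complex $\sfK^d$ of weight $0$ on $\Coh_0^d$. Its trace function is $L_1^{*d}$, where $L_1$ is the part of $L$ of degree $1$.

Write the direct sum of the constituents of $\sfK^d$ as $\sfG^d\oplus\sfR^d$, where $\sfR^d$ collects those that vanish on $\Coh_0^{d,\rss}$. On $\Coh_0^{d,\rss}$ the complex $\sfK^d$ is the local system $\mathit{sym}_*\sfE^{\boxtimes d}$, for $\mathit{sym}:C^d\to C^{(d)}$. So $\sfG^d$ is a sum of middle extensions of local systems, one of which is $\cL^d_\sfE$.

\emph{Step 1: indecomposable sheaves.} The subsheaves of $P$ with quotient of constant degree are the $P(-D)$. Hence the map $c:C^{(d)}\to\Coh_0^d$, $D\mapsto P_D$, identifies $C^{(d)}$ with the locus of surjections in the vector bundle $\Hom(P,T)$. In particular $c$ is smooth, and the stack of flags pulls back to $C^d$. For $d=1$ we get $c^*\cL^1_\sfE=j_{C,*}\sfE$. In general we get $c^*\sfK^d=\mathit{sym}_*(j_{C,*}\sfE)^{\boxtimes d}$.

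As $\mathit{sym}$ is finite, this pure sheaf is, up to shift, a middle extension from any dense open set. Thus $c^*\sfR^d=0$ and $c^*\cL^d_\sfE=(j_{C,*}\sfE)^{(d)}$. The second equation gives the stated values $L(P_{ax})$. By (P3), the first shows that $\tr_{\sfR^d}$ vanishes on indecomposable sheaves.

\emph{Step 2: induction on $d$.} We prove that $\sfR^d=0$ and that $L$ is multiplicative in degree $d$. For $d=1$ this is Lemma \ref{one}, which says $\Delta L_1=L_1\otimes1+1\otimes L_1$; here $1$ is the characteristic function of the zero sheaf. Since $\chi$ vanishes on torsion sheaves of constant degree, (\ref{green}) gives
$$\Delta(L_1^{*d})=\sum_a\binom da\,L_1^{*a}\otimes L_1^{*(d-a)}.$$
Let $\alpha,\beta$ be nonzero classes whose sum has constant degree $d$. If $\alpha$ is not constant, (W2) gives $\Res(\sfG^d\oplus\sfR^d)=0$.

If $\alpha$ has constant degree $a$, then by induction and (W2) every constituent of $\Res(\sfG^d\oplus\sfR^d)$ is a constituent of $\sfG^a\boxtimes\sfG^{d-a}$. It is therefore a middle extension from the locus where $A\oplus B\in\Coh_0^{d,\rss}$. On this locus $A$ and $B$ have disjoint supports, and $\Res$ is the pull-back along $(A,B)\mapsto A\oplus B$. Hence $\Res\sfR^d=0$ and $\Res\cL^d_\sfE\cong\cL^a_\sfE\boxtimes\cL^{d-a}_\sfE$.

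In both cases $\Delta L(A,B)=L(A)L(B)$ and $\Delta\tr_{\sfR^d}(A,B)=0$. Step 1 and Lemma \ref{indec} give $\tr_{\sfR^d}=0$, so $\sfR^d=0$. Finally, if $A\oplus B$ has non-constant degree, then $\Delta L(A,B)$ and $L(A)L(B)$ both vanish. \done{Proposition}

\section{Extending the cusp form to coherent sheaves}

\subsection{The cusp form}
Lafforgue's theorem, with its compatibility with the local correspondence \cite[VI.9, VII.5]{Laf}, attaches to the twist $\sfE(\frac{1-n}2)$ a cuspidal automorphic representation $\Pi$ of $\GL_n$ with the following components.
\begin{itemize}
\item For $x\notin S$, $\Pi_x$ is unramified with Satake parameters $q_x^{(n-1)/2}\alpha_i$, where the $\alpha_i$ are the eigenvalues of $\Frob_x$ on $\sfE$.
\item For $p\in S$, $\Pi_p$ is the Steinberg representation twisted by the character $\eta(g)=(q^{n-1}\lambda_p)^{\mathrm{val}\det g}$.
\end{itemize}
The Iwahori invariants of $\Pi_p$ form a line, on which the double coset of a diagonal matrix $g$ acts by $\eta(g)$. No larger parahoric subgroup fixes a nonzero vector \cite{Bo}.

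So $\Pi$ contains a function $f\neq0$ on $\Bun_{n,S}(\bF_q)$, unique up to a scalar. We set up Weil's dictionary so that $\diag(\varpi,1,\dots,1)$ corresponds to upper modifications of length one, $\varpi$ being a local parameter. For a closed point $x\notin S$ we then have
\begin{equation}\label{central}
\sum_{M/V\cong \cO/\cO(-x)}f(M)=q_x^{n-1}\tr(\Frob_x,\sfE)f(V),\qquad f(V(x))=c_xf(V),
\end{equation}
where $c_x:=q_x^{n(n-1)/2}\det(\Frob_x,\sfE)$. Extend $f$ by zero to all parabolic sheaves.

\begin{lemma}\label{theta}
\begin{enumerate}
\item $\Delta f(A,B)=0$ if $A$ and $B$ have positive rank.
\item There is a function $\theta$ on torsion sheaves, supported in constant degrees, with $\Delta f(T,B)=\theta(T)f(B)$ for all $B$. It satisfies
$$\sum_{a\geq0}\theta(P_{ax})t^a=h_x(t)/h_x(t/q_x).$$
\end{enumerate}
\end{lemma}
\pf If $B$ has torsion, then $\Delta f(A,B)=0=f(B)$. For bundles $A,B$, assertion (1) is the cuspidality of $f$. In general $\Ext^1(A/A_\tors,A_\tors)=0$, so by coassociativity $\Delta f(A,B)$ is the mean of $\Delta f(A/A_\tors,B_1)$ over the extensions $B_1$ of $A_\tors$ by $B$. This proves (1).

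For (2) we may take $B=V$ to be a bundle of rank $n$. Then
$$\Delta f(T,V)=\frac{|\Aut T|}{|\Ext^1(T,V)|}\sum_{M\supset V,\;M/V\cong T}f(M).$$
As a function on the bundles with a given type of flags, this is a vector of $\Pi$ fixed by the corresponding parahoric subgroups. So it is a multiple $\theta(T)f$ for full flags, and zero for all other types. If $V$ has full flags and $T$ has non-constant degree, no $M$ has full flags, and $\theta(T)=0$.

Let $T=P_{ax}$ with $a\geq1$. The factor in front of the sum is $(1-q_x^{-1})q_x^{(1-n)a}$. For $x\notin S$ the sum is the Hecke operator of $\diag(\varpi^a,1,\dots,1)$. Its eigenvalue is $q_x^{(n-1)a}\mathrm{P}_{(a)}(\alpha;q_x^{-1})$, where the Hall--Littlewood polynomials $\mathrm P_{(a)}$ satisfy
$$1+(1-q_x^{-1})\sum_{a\geq1}\mathrm P_{(a)}(\alpha;q_x^{-1})t^a=\prod_i\frac{1-\alpha_it/q_x}{1-\alpha_it}$$
\cite[V (3.3), III (2.10)]{Ma}. This is the claim at $x$.

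For $x=p\in S$, the $M$ in the sum are generated over $V$ by one vector of $\varpi^{-a}(V^{(i,p)}\setminus V^{(i-1,p)})$, where $i$ is the position of the top of $T$. The Iwahori group permutes these vectors transitively. So the sum is the operator of the double coset of a matrix $\diag(1,\dots,\varpi^a,\dots,1)$. Therefore $\theta(P_{ap})=(1-q^{-1})\lambda_p^a$, and the series is $(1-\lambda_pt/q)/(1-\lambda_pt)$. \done{Lemma}

\subsection{The extension}
Put $L'(T):=q^{(n-1)\deg T}L(T)$ and
$$\tilde f:=f*L',\qquad\text{that is,}\qquad\tilde f(M)=f(M/M_\tors)\,L'(M_\tors).$$

\begin{prop}\label{ftilde}
We have $\Delta\tilde f(A,B)=0$ if $A$ and $B$ have positive rank. For every torsion sheaf $T$ and every $M$,
$$\Delta\tilde f(M,T)=L'(T)\tilde f(M),\qquad\Delta\tilde f(T,M)=L(T)\tilde f(M).$$
\end{prop}
\pf Apply (\ref{green}) to $f*L'$. The function $L'$ is multiplicative, and only $B'=B_\tors$ contributes, so
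$$\Delta\tilde f(A,B)=L'(B_\tors)\sum_{A'\subset A_\tors}q^{-\rank B\cdot\deg A'}L'(A')\,\Delta f(A/A',B/B_\tors).$$
With Lemma \ref{theta}(1) this gives the first assertion, and for $B=T$ it gives the second. For $A=T$ it gives $\Delta\tilde f(T,M)=\mu(T)\tilde f(M)$ with
$$\mu(T):=\sum_{T'\subset T}q^{-\deg T'}L(T')\theta(T/T').$$
Since $\tilde f\neq0$, coassociativity shows that $\mu$ is multiplicative. It vanishes in non-constant degrees, and
$$\sum_a\mu(P_{ax})t^a=h_x(t/q_x)\cdot\frac{h_x(t)}{h_x(t/q_x)}=h_x(t).$$
So $\mu=L$ by Proposition \ref{mult} and Lemma \ref{indec}. \done{Proposition}

\section{The Fourier coefficients of $\tilde f$}

\subsection{Constant terms commute with Fourier transforms}
A \emph{$k$-pair} is a parabolic sheaf $M$, of any rank, together with a map $s:\Omega^{k-1}\to M$. Each $e\in\Ext^1(M,\Omega^k)$ defines a $(k+1)$-pair $(M_e,u_e)$, where $u_e$ is the inclusion of $\Omega^k$. For a function $\varphi$ on $(k+1)$-pairs define a function on $k$-pairs by
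$$\Phi\varphi(M,s):=\mean_{e\in\Ext^1(M,\Omega^k)}\psi(-\langle e,s\rangle)\,\varphi(M_e,u_e).$$
Fourier inversion gives
\begin{equation}\label{inversion}
\varphi(M_e,u_e)=\sum_s\psi(\langle e,s\rangle)\,\Phi\varphi(M,s).
\end{equation}
On functions on $k$-pairs we have two constant term operators, one with a fixed quotient $A$ and one with a fixed subsheaf $B$:
$$Q_A\varphi(B,s):=\mean_M\varphi(M,s),\qquad U_B\varphi(A,s):=\mean_M\mean_{\tilde s}\varphi(M,\tilde s).$$
In both formulas $M$ runs over the extensions of $A$ by $B$. In the second, $\tilde s$ runs over the lifts of $s$ to $M$, and we assume $\Ext^1(\Omega^{k-1},B)=0$ so that lifts exist.

\begin{lemma}\label{commute}
On functions on $(k+1)$-pairs we have $Q_A\Phi=\Phi Q_A$. If $\Ext^1(\Omega^{k-1},B)$ and $\Ext^1(\Omega^k,B)$ vanish, then
$$U_B\Phi=|\Hom(\Omega^{k-1},B)|^{-1}\,\Phi U_B.$$
\end{lemma}
\pf By coassociativity, both $Q_A\Phi\varphi(B,s)$ and $\Phi Q_A\varphi(B,s)$ are the mean of $\psi(-\langle e,s\rangle)\varphi(N,u)$ over all filtered sheaves $N$ with successive subquotients $\Omega^k$, $B$, $A$. Here $u$ is the inclusion of $\Omega^k$ and $e$ is the class of the induced extension of $B$ by $\Omega^k$.

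For the second identity, write
$$U_B\Phi\varphi(A,s)=\mean_M\;\mean_{e\in\Ext^1(M,\Omega^k)}\;\mean_{\tilde s}\;\psi(-\langle e,\tilde s\rangle)\,\varphi(M_e,u_e).$$
The lifts $\tilde s$ form a torsor under $\Hom(\Omega^{k-1},B)$, so the inner mean vanishes unless $e|_B=0$. The sequence
$$\Ext^1(A,\Omega^k)\to\Ext^1(M,\Omega^k)\to\Ext^1(B,\Omega^k)\to0$$
is exact, and its last term is dual to $\Hom(\Omega^{k-1},B)$. Hence
$$U_B\Phi\varphi(A,s)=|\Hom(\Omega^{k-1},B)|^{-1}\mean_{e\in\Ext^1(A,\Omega^k)}\psi(-\langle e,s\rangle)\mean_M\varphi\big(M\times_AA_e,(0,u_e)\big).$$
Now $M\mapsto(M\times_AA_e,(0,u_e))$ is an equivalence from the groupoid of extensions of $A$ by $B$ to that of extensions $N$ of $A_e$ by $B$ with a lift $\tilde u$ of $u_e$. The inverse is $N\mapsto N/\tilde u(\Omega^k)$. So the last mean is $U_B\varphi(A_e,u_e)$. \done{Lemma}

\subsection{A uniqueness lemma}
\begin{lemma}\label{unique}
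Let $\varphi$ be a function on $0$-pairs of rank $0$ which is an eigenfunction of $Q_T$ and $U_T$ for all torsion sheaves $T$. If $\varphi(0,0)=0$, then $\varphi=0$.
\end{lemma}
\pf Suppose not. Among the $T$ with $\varphi(T,\cdot)\neq0$ consider those of minimal length, and choose one with the largest number of indecomposable summands. Pick $x$ in its support. For a torsion sheaf $N$ let $\soc N$ and $N/\rad N$ be its largest semisimple subsheaf and quotient supported at $x$. The length of either is the number of summands of $N$ at $x$. We first note:

\smallskip
$(*)$ \emph{If $N$ and $T$ have the same composition factors, then every isomorphism $\rad N\to\rad T$ or $N/\soc N\to T/\soc T$ is induced by an isomorphism $N\to T$.}
\smallskip

Indeed, by (P3) all summands of $N$ except the simple ones at $x$ can be read off from $\rad N$, and the composition factors give the rest. So $N\cong T$. For uniserial $I,I'$ at $x$, the module $\Hom(I,I')$ is generated over the local ring by any map with longest image. If some map $\rad I\to\rad I'$ has image of length $l\geq1$, then by (P3) some map $I\to I'$ has image of length $l+1$. Thus $\End(T)\to\End(\rad T)$ is onto. A surjection of finite-dimensional algebras is onto on units, which proves $(*)$ for the radical. The other case is dual.

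Put $R:=\rad T$ and $\Sigma:=\soc T$, and let $v:\Omega^{-1}\to T$.

\emph{First case: $v$ lands in $R$.} By minimality $Q_{T/R}\varphi(R,v)=0$. An extension $N$ of $T/R$ by $R$ has $\rad N\subset R$. If the inclusion is strict, $N$ has more summands than $T$ and contributes $0$. Otherwise $(N,v)\cong(T,v)$ by $(*)$. Hence $\varphi(T,v)=0$.

\emph{Second case: $v$ does not land in $R$.} The same argument applied to $U_\Sigma\varphi(T/\Sigma,v)=0$ shows that the sum of $\varphi(T,v')$ over $v'\in v+\Hom(\Omega^{-1},\Sigma)$ vanishes. The $v'$ that land in $R$ contribute $0$ by the first case. It remains to see that every other $v'$ is conjugate to $v$ under $\Aut T$.

Let $Z$ be the unique simple quotient of $\Omega^{-1}$ at $x$. A vector space is not the union of two proper subspaces, so there is $a:T\to Z$ with $av\neq0$ and $av'\neq0$. As $v'-v$ has semisimple image at $x$, we can write $v'-v=bav$ with $b:Z\to T$. Then $(1+ba)v=v'$. The endomorphism $1+ab$ of $Z$ is invertible, because it carries $av$ to $av'\neq 0$. So $1+ba$ is invertible too.

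Thus $\varphi(T,v)=0$ for all $v$, a contradiction. \done{Lemma}

\subsection{Comparison with Laumon's construction}
Put $\varphi_n(M,s):=\tilde f(M)$ and $\varphi_k:=\Phi\varphi_{k+1}$ for $0\leq k<n$. The function $\varphi_k$ is supported on $k$-pairs of rank $k$.

\begin{prop}\label{coeff}
After multiplying $f$ by a nonzero scalar, the following hold.
\begin{enumerate}
\item $U_V\varphi_k=0$ for $0<k<n$ and every good bundle $V$ of rank $k$.
\item $\varphi_k(M,s)=0$ for $0<k<n$ if $s$ is not injective.
\item $\varphi_0(T,0)=L(T)$, and $\varphi_0(T,v)=0$ for $v\neq0$.
\item $\tr_{\sfF^k_{\sfE,!}}=(-1)^{w_k}\varphi_k$ on $\Hom_k^\inj$ for $1\leq k\leq n$.
\end{enumerate}
\end{prop}
\pf Let $V$ be a bundle of rank $k$ with $0<k<n$. By Proposition \ref{ftilde} we have $Q_V\varphi_n=0$, and $U_V\varphi_n=0$ if $V$ is good. By Lemma \ref{commute} the same holds for $\varphi_k$. This proves (1). It also proves (2): if $s$ lands in $T=M_\tors$ and $V=M/T$, then $\Ext^1(V,T)=0$, so $\varphi_k(M,s)=Q_V\varphi_k(T,s)$.

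For a torsion sheaf $T$ the same two results give
$$Q_T\varphi_0=L(T)\varphi_0,\qquad U_T\varphi_0=q^{-n\deg T}L'(T)\varphi_0=q^{-\deg T}L(T)\varphi_0.$$
Let $\varphi^\circ$ be the function described in (3). Since $L$ is multiplicative, $\varphi^\circ$ satisfies the same equations. By Lemma \ref{unique}, $\varphi_0=c\varphi^\circ$ with $c=\varphi_0(0,0)$.

If $c=0$, then (\ref{inversion}) and (2) show inductively that $f(V)=0$ whenever $\Hom(\Omega^{n-1},V)\neq0$. By (\ref{central}) this forces $f=0$. So $c\neq0$, and we rescale $f$ to get $c=1$, which is (3).

Now (\ref{inversion}) gives $\varphi_1(M,s)=L(M/s(\Omega^0))$ for injective $s$. By (\ref{inversion}) and (2), the $\varphi_k$ obey the recursion that defines the $\sfF^k_{\sfE,!}$, up to the signs $(-1)^{r_k}$. This proves (4). \done{Proposition}

From now on $f$ is normalized in this way over each finite extension of $\bF_q$.

\section{Cuspidality implies that $j_!\sfF^k_\sfE=j_{!*}\sfF^k_\sfE$}

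The next proposition gives part (1) of Theorem \ref{main} by induction on $k$.

\begin{prop}\label{clean}
Let $0<k<n$ and assume $\sfF^k_\sfE\cong\sfF^k_{\sfE,!}$. Then $\sfP:=j_{!*}\sfF^k_\sfE$ vanishes outside $\Hom_k^\inj$.
\end{prop}
\pf Suppose that $\sfP$ has a nonzero stalk at a geometric point $(M_0,s_0)$ with $s_0$ not injective. Choose such a point for which the length of $M_{0,\tors}$ is minimal.

Let $X$ be the stack of triples $(V,T,t)$, where $V$ is a good bundle with the class of $M_0/M_{0,\tors}$, $T$ has the class of $M_{0,\tors}$, and $t:\Omega^{k-1}\to T$ is a map. Let $\pi:Y\to X$ classify extensions $0\to V\to M\to T\to0$ together with a lift $s$ of $t$. Since $\Hom(T,V)=0$ and $\Ext^1(\Omega^{k-1},V)=0$, this is a vector bundle, with fibre $\Ext^1(\mathrm{cone}(t),V)$. Its zero section $z$ sends $(V,T,t)$ to $(V\oplus T,(0,t))$.

The map $g:Y\to\Hom_k$ which remembers only $(M,s)$ is smooth by (P4). It is invariant under scaling, since scaling changes only the embedding of $V$ into $M$. Let $\sfK$ be $g^*\sfP$, shifted to be perverse. It is $\bG_m$-equivariant and pure, say of weight $w$. The point $(M_0,s_0)$ lies in the image of $gz$, so it suffices to show $z^*\sfK=0$.

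At a point of $Y$ outside the zero section, either $s$ is injective or $M_\tors$ maps isomorphically onto a proper subsheaf of $T$. By minimality, $\sfK$ therefore vanishes at all such points where $s$ is not injective. By Proposition \ref{coeff}(2) and (4), $\tr_\sfK=\pm g^*\varphi_k$ outside the zero section, with a fixed sign, and $g^*\varphi_k$ vanishes on the zero section. The sum of $g^*\varphi_k$ over a fibre of $\pi$ is a multiple of $U_V\varphi_k(T,t)$, which is $0$ by Proposition \ref{coeff}(1). The trace formula and (W3) now give
$$\tr_{z^!\sfK}=\tr_{\bR\pi_!\sfK}=\tr_{z^*\sfK}.$$
Both $z^!\sfK$ and $z^*\sfK$ are pure of weight $w$, so by (W2) they have the same constituents in the same degrees. But $\sfK$ is a middle extension from an open substack which does not meet the zero section. So $z^*\sfK$ lies in perverse degrees $<0$, and $z^!\sfK$ lies in perverse degrees $>0$. Hence both are zero. \done{Proposition}

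\section{Descent and the Hecke property}

We now prove parts (2) and (3) of Theorem \ref{main}. We know that $\sfF^n_\sfE$ is irreducible or zero, and that its trace function $(-1)^{w_n}\tilde f(M)$ does not depend on the section $s$.

\subsection{Descent}\label{descent}
The projection $\rho:\Hom_n^\inj\to\Coh_n^d$ is smooth of relative dimension $r_n$, and its fibres are open subsets of vector spaces. Let $\cU$ be its image. The functor $\rho^*[r_n]$ on perverse sheaves on $\cU$ is fully faithful, preserves irreducibility, and has right adjoint ${}^pH^{-r_n}\bR\rho_*$ \cite[4.2.5, 4.2.6]{BBD}. The same holds for the projections $p_1,p_2$ of $\Hom_n^\inj\times_\cU\Hom_n^\inj$.

By (W2) we have $p_1^*\sfF^n_\sfE\cong p_2^*\sfF^n_\sfE$. By smooth base change, $p_1^*$ turns the counit of the adjunction for $\rho$ at $\sfF^n_\sfE$ into the counit for $p_1$ at $p_2^*\sfF^n_\sfE$. The latter is an isomorphism, hence so is the former. Thus $\sfF^n_\sfE$ descends to a perverse sheaf on $\cU$. It is irreducible or zero, has weight $w(d):=w_n-r_n$, and has trace function $(-1)^{w(d)}\tilde f$. We have
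\begin{equation}\label{weight}
w(d+1)=w(d)+n-1,
\end{equation}
and we use this to define $w(d)$ for all $d\in\bZ$.

Fix a closed point $x\notin S$ and any $d\in\bZ$. The open substacks $\cU_m:=\{M\mid M(mx)\in\cU\}$ increase with $m$ and exhaust $\Coh_n^d$. Pull the descended sheaf back along $M\mapsto M(mx)$, and twist it by the rank one sheaf on $\mathrm{Spec}\,\bF_q$ with eigenvalue $c_x^{-m}$. By (\ref{central}) and (\ref{weight}), the resulting sheaf on $\cU_m$ again has weight $w(d)$ and trace function $(-1)^{w(d)}\tilde f$. By (W2) these sheaves restrict to each other. Their common middle extension, for $m\gg0$, is a perverse sheaf $\tilde\sfA^d$ on $\Coh_n^d$ with this weight and trace function. It is irreducible or zero.

Let $\sfA_\sfE$ be the sheaf on $\Bun_{n,S}$ whose component $\sfA^d$ is the restriction of $\tilde\sfA^d$, and let $\sfA^\good_\sfE$ be its restriction to the good bundles.

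\subsection{The Hecke property}
First, \emph{$\tilde\sfA^d$ vanishes at every $M$ whose torsion has non-constant degree.} To see this, pull it back to the vector bundle $\Ext^1(T,V)$ over the pairs $(V,T)$, where $V$ is a bundle and $T$ has a fixed non-constant class. By (P4) and (W3) the restriction to the zero section is pure. Its trace function is $\pm\tilde f(V\oplus T)=0$, so it vanishes.

Now let $T$ have class $\un\epsilon$, and consider the stack of all non-split extensions $0\to V\to M\to T\to0$ with $V$ a bundle and $M\in\Coh_n^{d+1}$. It is smooth over $\Coh_n^{d+1}$. It is proper over the pairs $(V,T)$ with $T\in\overline{\Coh}{}_0^{\un\epsilon}$, the fibres being the projective spaces of $\Ext^1(T,V)$. It contains the Hecke stack as the open locus where $M$ is a bundle. Elsewhere $M_\tors$ is a nonzero proper subsheaf of $T$, so it has non-constant degree and $\tilde\sfA^{d+1}$ vanishes. Therefore $H^{\un\epsilon}\sfA^{d+1}$ is pure of weight $w(d+1)$. By Proposition \ref{ftilde}, its trace at $(V,T)$ is $(-1)^{w(d+1)}$ times
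$$\frac{|\Ext^1(T,V)|\,\Delta\tilde f(T,V)-\tilde f(V\oplus T)}{q-1}=
\begin{cases}q^{n-1}L(T)f(V)&\text{if }\un\epsilon=\un1,\\0&\text{otherwise.}\end{cases}$$
By (\ref{weight}) and (W2) we obtain $H^{\un1}\sfA^{d+1}\cong\sfA^d\boxtimes\overline\cL{}^1_\sfE\{n-1\}$, and $H^{\un\epsilon}\sfA^{d+1}=0$ for $\un\epsilon\neq\un1$.

The Hecke stack is proper over $\Bun_{n,S}\times C$, so $H^1_C\sfA^{d+1}$ is pure of weight $w(d+1)$ as well. Its trace at $(V,x)$ is obtained by summing the above over the $T$ supported at $x$, with weights $(q-1)/|\Aut T|$. At $p\in S$ there are $\binom nr$ sheaves $T$ with $r$ vanishing maps, each with $(q-1)^r$ automorphisms. By Lemma \ref{one} the weighted sum of the $L(T)$ is
$$\lambda_p\sum_{r=1}^n\binom nr(-1)^{r-1}=\lambda_p.$$
At $x\notin S$ it is $\tr(\Frob_x,\sfE)$. So (W2) gives $H^1_C\sfA^{d+1}\cong\sfA^d\boxtimes j_{C,*}\sfE\{n-1\}$.

Since $f\neq0$, some $\sfA^d$ is nonzero. By the last isomorphism $\sfA^{d+1}$ is then nonzero. Twisting by $\cO(x)$ shows that all $\sfA^d$ are nonzero, and that they are nonzero on the good locus for $d\gg0$. This completes the proof of (2) and of irreducibility.

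\subsection{Symmetry and uniqueness}
Over pairs of distinct points of $C-S$, the complex $H^1_CH^1_C\sfA^{d+2}$ with its $S_2$-action is pulled back from the space of reduced divisors $D$ of degree $2$. The complex on that space is obtained by integrating $\sfA^{d+2}$ over the $M\supset V$ with $M/V\cong\cO_D$. It is pure of weight $w(d+2)$. By (\ref{central}), applied to closed points of degree $1$ and $2$, it has the trace function of $\sfA^d\boxtimes\sfE^{(2)}\{2n-2\}$. So the two are isomorphic, and pulling back gives an equivariant isomorphism. By irreducibility the isomorphism in the theorem is a scalar multiple of this one, so it is equivariant too.

Finally let $\sfA'$ be a second perverse extension with the properties in (3). We use Gaitsgory's argument \cite[Proposition 1.5]{FGV}, which involves only modifications in $C-S$ and so is unaffected by the flags. The $n$-fold iterate of $H^1_C$, pushed forward to $(C-S)^{(n)}$, is the transform whose kernel is the Springer sheaf, and the eigensheaf isomorphism for it is $S_n$-equivariant. On the main diagonal, its sign-isotypic part says that the pull-back of $\sfA'$ along $(V,x)\mapsto V(x)$ is a Tate twist of $\sfA'\boxtimes\det\sfE$.

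So over $\overline\bF_q$ both $\sfA'$ and $\sfA_\sfE$ are invariant under $V\mapsto V(x)$, and they agree on each of the open substacks $\{V\mid V(mx)\text{ is good}\}$. These exhaust $\Bun^d_{n,S}$, and $\sfA^d$ is irreducible. Hence $\sfA'^d$ is the twist of $\sfA^d$ by a rank one sheaf on $\mathrm{Spec}\,\bF_q$. The Hecke property shows that this twist does not depend on $d$, and the good locus shows that it is trivial for $d\gg0$. Thus $\sfA'\cong\sfA_\sfE$. \done{Theorem \ref{main}}

\begin{thebibliography}{BBD}
\bibitem[Be]{Be} A. Beilinson, \emph{How to glue perverse sheaves}, Lecture Notes in Math. 1289 (1987), 42--51.
\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[Bo]{Bo} A. Borel, \emph{Admissible representations of a semi-simple group over a local field with vectors fixed under an Iwahori subgroup}, Invent. Math. 35 (1976).
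\bibitem[BV]{BV} N. Borne, A. Vistoli, \emph{Parabolic sheaves on logarithmic schemes}, Adv. Math. 231 (2012).
\bibitem[Br]{Br} T. Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).
\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[Dr1]{Dr1} V. Drinfeld, \emph{Two-dimensional $\ell$-adic representations of the fundamental group of a curve over a finite field and automorphic forms on $GL(2)$}, Amer. J. Math. 105 (1983).
\bibitem[Dr2]{Dr2} V. Drinfeld, \emph{Two-dimensional $\ell$-adic representations of the Galois group of a global field of characteristic $p$ and automorphic forms on $GL(2)$}, J. Soviet Math. 36 (1987).
\bibitem[Fa]{Fa} J. F{\ae}rgeman, \emph{Motivic realization of rigid $G$-local systems on curves and tamely ramified geometric Langlands}, arXiv:2405.18268.
\bibitem[FGT]{FGT} M. Finkelberg, V. Ginzburg, R. Travkin, \emph{Mirabolic affine Grassmannian and character sheaves}, Selecta Math. 14 (2009).
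\bibitem[FGV]{FGV} E. Frenkel, D. Gaitsgory, K. Vilonen, \emph{On the geometric Langlands conjecture}, J. Amer. Math. Soc. 15 (2002).
\bibitem[Ga]{Ga} D. Gaitsgory, \emph{On a vanishing conjecture appearing in the geometric Langlands correspondence}, Ann. of Math. 160 (2004).
\bibitem[Gr]{Gr} J. A. Green, \emph{Hall algebras, hereditary algebras and quantum groups}, Invent. Math. 120 (1995).
\bibitem[He]{He} J. Heinloth, \emph{Coherent sheaves with parabolic structure and construction of Hecke eigensheaves for some ramified local systems}, Ann. Inst. Fourier 54 (2004); cited after arXiv:math/0302210.
\bibitem[Il]{Il} L. Illusie, \emph{Autour du th\'eor\`eme de monodromie locale}, Ast\'erisque 223 (1994).
\bibitem[Ka]{Ka} M. Kapranov, \emph{Eisenstein series and quantum affine algebras}, J. Math. Sci. 84 (1997).
\bibitem[Laf]{Laf} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).
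\bibitem[La1]{La1} G. Laumon, \emph{Correspondance de Langlands g\'eom\'etrique pour les corps de fonctions}, Duke Math. J. 54 (1987).
\bibitem[La2]{La2} G. Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65 (1987).
\bibitem[La3]{La3} G. Laumon, \emph{Faisceaux automorphes pour $GL(n)$: la premi\`ere construction de Drinfeld}, arXiv:alg-geom/9511004.
\bibitem[Lu]{Lu} G. Lusztig, \emph{Character sheaves II}, Adv. Math. 57 (1985).
\bibitem[Ma]{Ma} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford, 1995.
\bibitem[O1]{O1} OpenAI, \emph{Constructible tame Hecke eigensheaves in positive characteristic}, preprint (2026), github.com/openai/math.
\bibitem[O2]{O2} OpenAI, \emph{Tame Hecke eigensheaves with several marked points}, preprint (2026), github.com/openai/math.
\bibitem[Sch]{Sch} O. Schiffmann, \emph{Lectures on Hall algebras}, arXiv:math/0611617.
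\bibitem[Sha]{Sha} J. Shalika, \emph{The multiplicity one theorem for $GL_n$}, Ann. of Math. 100 (1974).
\bibitem[Yo]{Yo} K. Yokogawa, \emph{Infinitesimal deformation of parabolic Higgs sheaves}, Internat. J. Math. 6 (1995).
\end{thebibliography}

\end{document}
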